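\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\EE{{\mathbb E}}
\def\cV{{\mathcal V}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\fm{{\mathfrak m}}
\def\bn{{\mathbf n}}
\def\eps{{\varepsilon}}
\def\ha{{\hat a}}
\def\tr{\operatorname{tr}}
\def\inn{\operatorname{int}}

\begin{document}

\title{Szeg\H{o}'s theorem for orthogonal expansions on convex bodies and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Szeg\H{o}'s theorem for arbitrary measures on an arbitrary convex body in $\RR^d$ and on the sphere. The normalized Gram determinant of the monic orthogonal polynomials of degree $n$ converges to the geometric mean of the density. The eigenvalues of the normalized Gram matrix are asymptotically distributed as the geometric means of the density along extremal inscribed ellipses, or along great circles. The proof starts from an exact localization identity for the kernels of the orthogonal expansion.
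\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Orthogonal expansions in several variables are well understood when their kernels have closed formulas. For the classical weights on the sphere, ball and simplex, Ivanov, Petrushev and Xu \cite{IPX} obtained smoothed kernels of sub-exponential decay, and they found that decay breaks down already on the square. In one variable, the step from classical weights to general measures is Szeg\H{o}'s theorem. We show here that a weak but exact form of localization survives on every convex body. We then use it to prove Szeg\H{o}'s theorem there, and on the sphere, with no assumption on the measure.

\subsection{A localization identity}

Let $K\subset\RR^d$ be a convex body and let $\fm$ be Lebesgue measure on $K$. Let $\Pi_n$ be the space of polynomials of degree at most $n$, and put
$$
\cV_n:=\Pi_n\ominus\Pi_{n-1}\ \text{ in } L^2(K),\qquad r_n:=\dim\cV_n=\tbinom{n+d-1}{d-1}.
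$$
Let $P_n(x,y)$ be the kernel of the orthogonal projector $Q_n$ onto $\cV_n$. The localization principle of \cite{PX,IPX} concerns the kernels $L_n(x,y):=\sum_j\ha(j/n)P_j(x,y)$, where $\ha$ is a smooth, compactly supported, real cutoff function. With $\bn$ denoting the outer unit normal, we shall see that
\begin{equation}\label{identity}
\int_K\int_{\partial K}(x-y)\cdot\bn(x)\,L_n(x,y)^2\,dS(x)\,dy
=\sum_{j\ge0}(j+d)r_j\Big[\ha\Big(\frac{j+1}n\Big)-\ha\Big(\frac jn\Big)\Big]^2 .
\end{equation}
The factor $(x-y)\cdot\bn(x)$ is the distance from $y$ to the supporting hyperplane at $x$. The right side is $O(n^{d-1})$. If $y$ is replaced by a fixed point in this factor, the integral has order $n^{d+1}$. So, on average, $L_n(x,\cdot)$ lives within distance $n^{-2}$ of the supporting hyperplane. This is consistent with the spreading along an edge of the square observed in \cite[\S10]{IPX}.

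\subsection{Szeg\H{o}'s theorem}

Let $\mu=w\,dx+\mu_s$ be a finite positive Borel measure on $K$, with $\mu_s$ singular. Define a nonnegative operator $M_n(\mu)$ on $\cV_n$ by
\begin{equation}\label{defM}
\langle M_n(\mu)p,p\rangle:=\min_{q\in\Pi_{n-1}}\int_K|p-q|^2\,d\mu,\qquad p\in\cV_n .
\end{equation}
This is the Gram matrix of the monic $\mu$-orthogonal polynomials of degree $n$, normalized by the same matrix for $\fm$. If the moment determinants $\Delta_n(\mu):=\det\big(\int x^{a+b}d\mu\big)_{|a|,|b|\le n}$ do not vanish, then
\begin{equation}\label{detM}
\det M_n(\mu)=\frac{\Delta_n(\mu)/\Delta_{n-1}(\mu)}{\Delta_n(\fm)/\Delta_{n-1}(\fm)} .
\end{equation}
Let $\mu_K$ be the equilibrium probability measure of $K$, given explicitly in \eqref{volume} below.

\begin{theorem}\label{thm:det}
For every convex body $K\subset\RR^d$ and every finite positive measure $\mu=w\,dx+\mu_s$ on $K$, we have $\int\log^+w\,d\mu_K<\infty$ and
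$$
\lim_{n\to\infty}\big(\det M_n(\mu)\big)^{1/r_n}=\exp\int_K\log w\,d\mu_K .
$$
\end{theorem}

In particular, the limit always exists and does not depend on $\mu_s$. It is positive exactly when $\log w\in L^1(\mu_K)$.

\subsection{Szeg\H{o}'s theorem along ellipses}

For $d\ge2$ the matrix $M_n(\mu)$ carries much more information than its determinant. Let $\cE$ be the compact convex set of all curves
$$
\gamma(t)=x+v\sin t+c\,(1-\cos t),\qquad x,v,c\in\RR^d,
$$
that lie in $K$. We call them ellipses, even if they are degenerate. Put
$$
h(x,\xi):=\max\{\xi\cdot\dot\gamma(0):\gamma\in\cE,\ \gamma(0)=x\},\qquad
\Omega:=\{(x,\xi)\in \inn K\times\RR^d: h(x,\xi)\le1\}.
$$
Burns, Levenberg, Ma'u and R\'ev\'esz \cite[Theorems 1.1 and 4.1]{BLMR} proved that $\mu_K$ has no mass on $\partial K$ and that, in our notation,
\begin{equation}\label{volume}
d\mu_K=\frac{d!}{(2\pi)^d}\,\big|\{\xi:h(x,\xi)\le1\}\big|\,dx .
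\qquad\text{Hence}\quad |\Omega|=\frac{(2\pi)^d}{d!}.
\end{equation}
For almost every $\sigma=(x,\xi)$ the maximum defining $h$ is attained by a single ellipse $\gamma_\sigma$ (Theorem~\ref{thm:ellipses}). Let $\lambda$ be the distribution of $\gamma_\sigma$ when $\sigma$ is uniformly distributed in $\Omega$, and set
$$
\cG_w(\gamma):=\exp\Big(\frac1{2\pi}\int_0^{2\pi}\log w(\gamma(t))\,dt\Big).
$$

\begin{theorem}\label{thm:eig}
For every $K$ and $\mu$ as in Theorem~\ref{thm:det}, $\cG_w(\gamma)$ is a well defined number in $[0,\infty)$ for $\lambda$-almost every $\gamma$. For every bounded continuous function $\phi$ on $[0,\infty)$,
$$
\lim_{n\to\infty}\frac1{r_n}\tr\phi\big(M_n(\mu)\big)=\int_{\cE}\phi\big(\cG_w(\gamma)\big)\,d\lambda(\gamma).
$$
\end{theorem}

Thus Szeg\H{o}'s theorem holds one ellipse at a time. It remains informative when $w$ vanishes on a set of positive measure, where the classical theorem gives only the limit zero. Taking $w$ to be an indicator function gives the following.

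\begin{corollary}\label{cor:sets}
Let $E\subset K$ be measurable and $0<\delta<1$. The proportion of eigenvalues of $M_n(\mathbf 1_E\,dx)$ that exceed $\delta$ converges to $\lambda\{\gamma:\gamma(t)\in E\text{ for a.e. }t\}$.
\end{corollary}

Both theorems also hold on the sphere, with great circles in place of ellipses (Theorem~\ref{thm:sphere}).

\subsection{Earlier work}

For $d=1$, Theorem~\ref{thm:det} is Szeg\H{o}'s theorem in the general form due to Verblunsky, Kolmogorov and Krein; see \cite{Sz,Si}. Helson and Lowdenslager \cite{HL} extended that theorem to tori, with a half-space of frequencies in place of the filtration by degree. On spheres and Zoll manifolds, determinant asymptotics for positive weights with some smoothness were obtained in \cite{Ok,GO}. The related linear problem for spectral clusters was treated in \cite{We,Wi}.

For general compact sets, the work of Berman, Boucksom and Witt Nystr\"om \cite{BB,BBW} gives the limit of $(\Delta_n(w\,dx)/\Delta_n(\fm))^{1/\dim\Pi_n}$ for continuous positive $w$. This is an average of Theorem~\ref{thm:det} over all degrees up to $n$. Local limits of the Christoffel--Darboux kernel, which also involve all degrees at once, were found in \cite{KL} and, on symmetric convex bodies, by Huang \cite{Hu}. To our knowledge, Theorems~\ref{thm:det} and~\ref{thm:eig} are new for every convex body of dimension $d\ge2$, including the disk.

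The main new ingredient is Theorem~\ref{thm:limit}, which shows that the limits exist for all measures. Averaged asymptotics for well behaved measures then suffice to identify them. Several tools are classical. The boundary integral in \eqref{identity} is of Rellich type \cite{Re}, and Lemma~\ref{lem:chain} is a computation with chain sequences \cite{Ch}. The use of semicontinuity follows Verblunsky and Killip--Simon \cite{KS}. The Lebesgue point argument in \S\ref{packets} is modeled on \cite{MNT}, and the extremal ellipses come from \cite{Sa,BLM,BLMR}.

The paper is arranged as follows. Section~\ref{examples} contains examples. In \S\ref{limits} we prove \eqref{identity} and the existence of the limits. Sections~\ref{ellipses} and~\ref{packets} treat the ellipses and the averaged asymptotics. The main theorems are proved in \S\ref{proofs} for convex bodies and in \S\ref{sphere} for spheres. In \S\ref{fails} we show that convexity cannot be dropped.

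Throughout, measures are finite and positive. We write $N_n:=\dim\Pi_n$ and $S_n:=Q_0+\dots+Q_n$, and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. A measure is \emph{nondegenerate} if no nonzero polynomial vanishes almost everywhere with respect to it. Definition \eqref{defM} shows that $M_n(\mu)$ increases with $\mu$, and that $M_n(\mu+\eps\mu')\downarrow M_n(\mu)$ as $\eps\downarrow0$.

\section{Szeg\H{o}'s theorem along ellipses: Simple examples}\label{examples}

We shall use that a real trigonometric polynomial $g$ of degree one with $|g|\le1$ satisfies $\dot g^2\le1-g^2$.

Consider first the cube $[-1,1]^d$. Here $h(x,\xi)=\sum_j|\xi_j|(1-x_j^2)^{1/2}$, and $\lambda$ is the distribution of
$$
\gamma(t)=\big(\cos(t+\theta_1),\dots,\cos(t+\theta_d)\big)
$$
with independent uniform phases $\theta_j$. For a product weight $\cG_w$ is constant, and Theorem~\ref{thm:eig} follows from the univariate theorem. For other weights $\cG_w$ depends on the phase differences.

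On the unit ball, $h(x,\xi)^2=|\xi|^2-(x\cdot\xi)^2$, and $\lambda$ is the distribution of the projection of a uniformly random great circle of $\SS^d$. For the disk this is a centered ellipse with semi-axes $1$ and $b$, where $b$ is uniform on $[0,1]$. If $\mu$ is area measure on the annulus $R\le|x|\le1$, then a proportion $1-R$ of the eigenvalues of $M_n(\mu)$ cluster at $1$, and the rest cluster at $0$.

For $w(x)=\exp(-|x|^{-2})$ on the disk we get $\cG_w=e^{-1/b}$. The limiting distribution has no atom at $0$, although $(\det M_n)^{1/r_n}\to0$.

\section{Existence of the limits}\label{limits}

\begin{theorem}\label{thm:limit}
Let $\mu$ be a measure on $K$ and let $\tau\ge0$. If $\tau=0$, assume that $\mu$ is nondegenerate. Put $s_m:=r_m^{-1}\log\det(M_m(\mu)+\tau)$. Then
$$
s(\mu,\tau):=\lim_{n\to\infty}s_n
$$
exists in $[-\infty,\infty)$. More precisely, there are numbers $\alpha_m\in(-1,1)$, each a continuous function of $s_0,\dots,s_{m+1}$, such that
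\begin{equation}\label{product}
e^{s(\mu,\tau)}=\frac{d!}{\Gamma(1+d/2)^2}\,e^{s_0}\prod_{m=0}^\infty(1-\alpha_m^2).
\end{equation}
Moreover, for every measure $\mu'$ on $K$,
\begin{equation}\label{above}
s(\mu+\eps\mu',\tau)\downarrow s(\mu,\tau)\qquad\text{as }\eps\downarrow0 .
\end{equation}
\end{theorem}

For the proof we need a matrix form of \eqref{identity} and two lemmas.

Let $\cH_m$ be the space of real homogeneous polynomials of degree $m$, with the Fischer inner product $[x^a,x^b]:=a!\,\delta_{ab}$. Adjoints in this section refer to this product, so $\partial_j$ is the adjoint of multiplication by $x_j$. For an operator $Y$ on $\cH_m$ put
$$
\Phi_m(Y):=\frac1{m+1}\sum_{j=1}^dx_jY\partial_j ,
$$
which is an operator on $\cH_{m+1}$. The map $\Phi_m$ preserves positivity. We have $\sum_j x_j\partial_j=m+1$ on $\cH_{m+1}$ and $\sum_j\partial_jx_j=m+d$ on $\cH_m$. Also
$$
c_m:=(m+d)r_m=(m+1)r_{m+1}.
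$$
Therefore
\begin{equation}\label{unital}
\Phi_m(I)=I,\qquad r_{m+1}^{-1}\tr\Phi_m(Y)=r_m^{-1}\tr Y .
\end{equation}
Define a symmetric operator $C_m$ on $\cH_m$ by $[C_mH,H]:=\min_{q\in\Pi_{m-1}}\int|H-q|^2d\mu$, and let $B_m$ be the same operator for $\fm$. Then $M_m(\mu)$ is similar to $B_m^{-1}C_m$.

\begin{proposition}\label{prop:rellich}
Let $Y_m$ be operators on $\cH_m$, finitely many of them nonzero. Then
\begin{equation}\label{key}
\sum_m(2m+d)\tr\big(Y_m^*C_mY_mB_m^{-1}\big)
\ge2\sum_m(m+1)\tr\big(Y_{m+1}^*C_{m+1}\Phi_m(Y_m)B_{m+1}^{-1}\big).
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
Replacing $\mu$ by $\mu+\eps\fm$ and letting $\eps\downarrow0$, we may assume that $\mu$ is nondegenerate. Choose an orthonormal basis $\{p_{m,i}\}_i$ of $\cV_m$, and let $H_{m,i}$ be the leading form of $p_{m,i}$. For every operator $T$ on $\cH_m$,
\begin{equation}\label{tracebasis}
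\sum_i[TH_{m,i},H_{m,i}]=\tr(TB_m^{-1}).
\end{equation}
Let $q_{m,i}$ be the polynomial with leading form $Y_mH_{m,i}$ that is $\mu$-orthogonal to $\Pi_{m-1}$. Put
$$
F(x,y):=\sum_{m,i}p_{m,i}(x)q_{m,i}(y).
$$
By convexity, $(x-y)\cdot\bn(x)\ge0$ for $y\in K$ and almost every $x\in\partial K$. The divergence theorem gives
\begin{equation}\label{div}
0\le\int_K\int_{\partial K}(x-y)\cdot\bn(x)F^2\,dS(x)\,d\mu(y)
=\iint\big(d\cdot F^2+2F\,(x-y)\cdot\nabla_xF\big)\,dx\,d\mu(y).
\end{equation}

The polynomials $q_{m,i}$ with different $m$ are $\mu$-orthogonal, and $x\cdot\nabla p_{m,i}-mp_{m,i}\in\Pi_{m-1}$. Hence, by \eqref{tracebasis}, the terms $d\cdot F^2+2F\,x\cdot\nabla_xF$ integrate to the left side of \eqref{key}.

The remaining term is $-2$ times
$$
\sum_{j}\sum_{m,i}\sum_{m',i'}\langle p_{m,i},\partial_jp_{m',i'}\rangle_{\fm}\,
\langle y_jq_{m,i},q_{m',i'}\rangle_\mu .
$$
The first factor vanishes unless $m'\ge m+1$, and the second vanishes unless $m'\le m+1$. So only $m'=m+1$ contributes, and then both factors depend on leading forms alone. Indeed,
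$$
\sum_i\langle p_{m,i},\partial_jp_{m+1,i'}\rangle_\fm\, H_{m,i}=\partial_jH_{m+1,i'},
$$
so the terms with a given $m$ add up to
$$
\sum_{j,i'}\big[C_{m+1}x_jY_m\partial_jH_{m+1,i'},\,Y_{m+1}H_{m+1,i'}\big].
$$
By \eqref{tracebasis}, this yields the right side of \eqref{key}. \qed

\smallskip

Take $\mu=\fm$ and $Y_m=\ha(m/n)I$. Then $F=L_n$. Since $(2m+d)r_m=c_m+c_{m-1}$, with $c_{-1}:=0$, the equality in \eqref{div} becomes \eqref{identity}.

\begin{lemma}\label{lem:det}
Let $\Phi_m$ preserve positivity and satisfy \eqref{unital}. For positive definite $Z$ on $\cH_m$ and $Z'$ on $\cH_{m+1}$,
$$
\tr\big((Z')^{-1}\Phi_m(Z)\big)\ge r_{m+1}\,(\det Z)^{1/r_m}(\det Z')^{-1/r_{m+1}} .
$$
\end{lemma}

\noindent{\bf Proof.}
For a unit vector $e$, the functional $f\mapsto[\Phi_m(f(Z))e,e]$ is a probability measure on the spectrum of $Z$. Jensen's inequality gives $\log[\Phi_m(Z)e,e]\ge[\Phi_m(\log Z)e,e]$. Sum this over an orthonormal eigenbasis of $\Phi_m(Z)$ and use \eqref{unital}. We obtain
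$$
(\det\Phi_m(Z))^{1/r_{m+1}}\ge(\det Z)^{1/r_m}.
$$
It remains to apply the inequality between the arithmetic and geometric means to the eigenvalues of $(Z')^{-1}\Phi_m(Z)$, which are positive. \qed

\begin{lemma}\label{lem:chain}
Let $c_m>0$, put $\rho_m:=c_{m+1}/c_m$, and assume that $\sum(\rho_m-1)^2<\infty$. Suppose that real numbers $s_m$ satisfy
\begin{equation}\label{chain}
\sum_{m\ge0}c_m\big(g_m^2+g_{m+1}^2-2e^{(s_{m+1}-s_m)/2}g_mg_{m+1}\big)\ge0
\end{equation}
for all finitely supported sequences $g_m\ge0$. Then there are $\alpha_m\in(-1,1)$, depending continuously on $s_0,\dots,s_{m+1}$, such that
$$
\lim_{n\to\infty}e^{s_n}=e^{s_0}\prod_{m\ge0}\frac{(1+\rho_m)^2}{4\rho_m}\prod_{m\ge0}(1-\alpha_m^2).
$$
\end{lemma}

\noindent{\bf Proof.}
Replacing $g_m$ by $|g_m|$ can only lower the form \eqref{chain}, so this tridiagonal form is positive semidefinite. Its off-diagonal entries are nonzero, so all pivots in its Cholesky decomposition are positive. Write the pivots as $c_mu_m$. Then $u_0=1$ and
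$$
\rho_mu_{m+1}=1+\rho_m-e^{s_{m+1}-s_m}/u_m .
$$
Thus $0<\rho_mu_{m+1}<1+\rho_m$, and we can define $\alpha_m\in(-1,1)$ by $2\rho_mu_{m+1}=(1+\rho_m)(1+\alpha_m)$. The recursion now reads
$$
2e^{s_{m+1}}=u_me^{s_m}(1+\rho_m)(1-\alpha_m).
$$
Multiplying by $u_{m+1}$ and iterating, we get
$$
e^{s_{n+1}}=\frac{(1+\rho_n)(1-\alpha_n)}2\,e^{s_0}\prod_{m<n}\frac{(1+\rho_m)^2}{4\rho_m}(1-\alpha_m^2).
$$
The product of the factors $(1+\rho_m)^2/(4\rho_m)=1+(\rho_m-1)^2/(4\rho_m)$ converges. The first fraction is bounded, and it tends to $1$ if $\prod(1-\alpha_m^2)>0$. The claim follows. \qed

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:limit}.}
Inequality \eqref{key} is linear in $(C_m)$ and holds for $(B_m)$. Hence it holds for $C_m':=C_m+\tau B_m$, which is positive definite. Put
$$
Z_m:=C_m'^{\,-1/2}\big(C_m'^{\,1/2}B_mC_m'^{\,1/2}\big)^{1/2}C_m'^{\,-1/2}.
$$
This operator is positive definite, $Z_mC_m'Z_m=B_m$, and $(\det Z_m)^{1/r_m}=e^{-s_m/2}$.

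Take $Y_m=g_mZ_m$ with $g_m\ge0$. Since $Z_{m+1}C'_{m+1}=B_{m+1}Z_{m+1}^{-1}$, inequality \eqref{key} and Lemma~\ref{lem:det} give
\begin{align*}
\sum_m(c_m+c_{m-1})g_m^2
&\ge2\sum_m(m+1)g_mg_{m+1}\tr\big(Z_{m+1}^{-1}\Phi_m(Z_m)\big)\\
&\ge2\sum_mc_me^{(s_{m+1}-s_m)/2}g_mg_{m+1}.
\end{align*}
This is \eqref{chain}, with $\rho_m=1+d/(m+1)$. Lemma~\ref{lem:chain} yields \eqref{product}, because
$$
\prod_{k\ge1}\frac{(k+d/2)^2}{k(k+d)}=\frac{d!}{\Gamma(1+d/2)^2}.
$$

By \eqref{product}, $e^{s(\mu,\tau)}$ is an infimum of continuous functions, each depending on finitely many $s_m$. Every $s_m$ is continuous as $\eps\downarrow0$ along $\mu+\eps\mu'$. Hence $\limsup_{\eps\downarrow0}s(\mu+\eps\mu',\tau)\le s(\mu,\tau)$. Monotonicity gives the opposite inequality, and \eqref{above} follows. \qed

\section{Extremal ellipses}\label{ellipses}

Since $\cE$ is convex, $h(x,\xi)$ is concave in $x$. For $x\in\inn K$ it is a norm in $\xi$. Hence $h$ is positive and continuous on $O:=\inn K\times(\RR^d\setminus\{0\})$. We call $\gamma\in\cE$ \emph{extremal} for $\sigma=(x,\xi)$ if $\gamma(0)=x$ and $\xi\cdot\dot\gamma(0)=h(\sigma)$.

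\begin{theorem}\label{thm:ellipses}
For almost every $\sigma\in O$ there is exactly one extremal ellipse $\gamma_\sigma$. The measure $\lambda$ is invariant under the shifts $\gamma\mapsto\gamma(t+\cdot)$. Consequently, under $\lambda$ the point $\gamma(t)$ has distribution $\mu_K$ for every $t$.
\end{theorem}

We first describe the extremal ellipses by duality.

\begin{lemma}\label{lem:dual}
Let $\sigma=(x,\xi)\in O$. There are at most $2d+1$ affine functions $\ell_j\ge0$ on $K$, and numbers $\kappa_j>0$ and $t_j\in(0,2\pi)$, such that every extremal $\gamma$ satisfies
\begin{equation}\label{cert}
\sum_j\ell_j\equiv\sum_j\kappa_j=h(\sigma),\qquad
\ell_j(\gamma(t))=\kappa_j\big(1-\cos(t-t_j)\big),\qquad \xi=\xi(0),
\end{equation}
where $\xi(t):=\sum_j\cot\frac{t-t_j}2\,\nabla\ell_j$. If $K$ is a polytope, each $\ell_j$ can be taken to vanish on a facet.

Whenever \eqref{cert} holds and $\gamma(t)\in\inn K$, the ellipse $\gamma(t+\cdot)$ is extremal for $(\gamma(t),\xi(t))$, and $h(\gamma(t),\xi(t))=h(\sigma)$.
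\end{lemma}

\noindent{\bf Proof.}
The pairs $(v,c)$ for which $x+v\sin t+c(1-\cos t)$ lies in $K$ form the polar of the compact set
$$
\{(z\sin t,\ z(1-\cos t)):\ z\in(K-x)^\circ,\ 0\le t\le2\pi\},
$$
where $(K-x)^\circ$ is the polar body. By the bipolar theorem and Carath\'eodory's theorem,
$$
(\xi,0)=\sum_j\kappa_j\big(z_j\sin t_j,\ z_j(1-\cos t_j)\big),\qquad \kappa_j>0,\quad\sum_j\kappa_j=h(\sigma),
$$
with at most $2d+1$ terms. For a polytope we may take the $z_j$ to be vertices of $(K-x)^\circ$.

If $\gamma$ is extremal, then $h(\sigma)=\sum_j\kappa_jz_j\cdot(\gamma(t_j)-x)$. This forces $z_j\cdot(\gamma(t_j)-x)=1$ for all $j$, so $t_j\in(0,2\pi)$. Put
$$
\ell_j(y):=\kappa_j(1-\cos t_j)\big(1-z_j\cdot(y-x)\big).
$$
Then $\sum_j\nabla\ell_j=0$ and $\xi=\xi(0)$. The function $\ell_j\circ\gamma$ is a nonnegative trigonometric polynomial of degree one that vanishes at $t_j$. Its value at $0$ shows that it has the stated form. Averaging over $t$, we see that the constant $\sum\ell_j$ equals $\sum\kappa_j$.

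Now assume \eqref{cert} and $\gamma(t)\in\inn K$. Then $t\not\equiv t_j\pmod{2\pi}$. For every $\beta\in\cE$ with $\beta(0)=\gamma(t)$, the relation $\sum\nabla\ell_j=0$ gives
$$
0\le\sum_j\frac{\ell_j(\beta(t_j-t))}{1-\cos(t_j-t)}=\sum_j\kappa_j-\xi(t)\cdot\dot\beta(0).
$$
Equality holds for $\beta=\gamma(t+\cdot)$. \qed

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:ellipses}.}
\emph{Uniqueness.}
As $h$ is concave in $x$ and convex in $\xi$, the set-valued map $T:=(-\partial_xh)\times\partial_\xi h$ is monotone. The set $\partial_\xi h(\sigma)$ consists of the velocities $\dot\gamma(0)$ of the extremal ellipses. We use Mignot's theorem \cite{Mi}; see also \cite[Theorem 3.2]{AA}. It states that at almost every interior point $\sigma$ of its domain, a monotone map takes a single value $a$, and there is a matrix $D$ such that
$$
a'=a+D(\sigma'-\sigma)+o(|\sigma'-\sigma|)\qquad\text{for } a'\in T(\sigma').
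$$

Let $\gamma_1,\gamma_2$ be extremal for such a point $\sigma$. They have the same initial velocity, so $\gamma_1-\gamma_2=c(1-\cos t)$ for some $c\in\RR^d$. By Lemma~\ref{lem:dual}, for small $t$ we have $\dot\gamma_i(t)\in\partial_\xi h(\gamma_i(t),\xi(t))$, with the same smooth curve $\xi(t)$ for $i=1,2$. The two points $(\gamma_i(t),\xi(t))$ lie within $O(t)$ of $\sigma$ and within $O(t^2)$ of each other. Hence $c\sin t=\dot\gamma_1(t)-\dot\gamma_2(t)=o(t)$, and $c=0$.

\smallskip

\emph{Invariance for polytopes.}
Write $\ell_j=m_j\ell^{(j)}$ and $\kappa_j=m_jb_j$, where $\ell^{(j)}$ belongs to a fixed finite list of facet functions. Extremality and \eqref{cert} are semialgebraic conditions on $\sigma$, $\gamma$, $m_j$, $b_j$, $\cos t_j$, $\sin t_j$. By semialgebraic choice and cell decomposition \cite{vD}, these data can be chosen as smooth functions of $\sigma$, with locally constant facets, on an open subset of $O$ of full measure.

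Each $\gamma_\sigma$ meets $\partial K$ only finitely often in a period. By Fubini's theorem, for almost every $t$ both points $\gamma_\sigma(\pm t)$ are interior for almost every $\sigma$. Fix such a $t$. The maps
$$
\Theta_{\pm t}(\sigma):=(\gamma_\sigma(\pm t),\xi_\sigma(\pm t))
$$
are then smooth on an open set of full measure, and they preserve $h$. Differentiating with respect to $\sigma$, we find
\begin{align*}
\xi(t)\cdot d\gamma(t)
&=\sum_jm_j\cot\frac{t-t_j}2\;d\big[b_j(1-\cos(t-t_j))\big]\\
&=\sum_jm_j\,d\big[b_j\sin(t-t_j)\big]-\sum_j\kappa_j\,dt_j .
\end{align*}
The first sum in the last line equals $\sum_j\nabla\ell_j\cdot d\dot\gamma(t)=0$. The second does not depend on $t$. Therefore $\Theta_{\pm t}$ preserve the form $\xi\cdot dx$. In particular, they are local diffeomorphisms with Jacobian $1$.

By uniqueness and Lemma~\ref{lem:dual}, $\gamma_{\Theta_t\sigma}=\gamma_\sigma(t+\cdot)$ for almost every $\sigma$. So $\Theta_{-t}\Theta_t(x,\xi)=(x,\xi')$ on an open set of full measure. This map also preserves $\xi\cdot dx$, and hence $\xi'=\xi$. Thus, off a null set, $\Theta_t$ is an injective volume preserving map of $\Omega$ into itself. As $|\Omega|<\infty$, it preserves Lebesgue measure on $\Omega$. So $\lambda$ is invariant under almost every shift, and by continuity under all shifts.

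\smallskip

\emph{Invariance in general.}
Assume $0\in\inn K$, and choose polytopes $K_i$ with $\theta_iK\subset K_i\subset K$ and $\theta_i\uparrow1$. Then
$$
\theta_ih(x/\theta_i,\xi)\le h_{K_i}(x,\xi)\le h(x,\xi),
$$
so $h_{K_i}\to h$ pointwise on $O$. The indicator functions of the corresponding sets $\Omega_i$ converge to $\mathbf 1_\Omega$ almost everywhere, and by \eqref{volume} also in $L^1$. Any limit of ellipses extremal for $\sigma$ in $K_i$ is extremal for $\sigma$ in $K$. By uniqueness, these ellipses converge to $\gamma_\sigma$ for almost every $\sigma$. Hence $\lambda_{K_i}\to\lambda$ weakly, and $\lambda$ is invariant.

The last assertion of the theorem holds for $t=0$ by \eqref{volume}, and therefore for all $t$. \qed

\section{Wave packets and averaged asymptotics}\label{packets}

This section supplies the two auxiliary facts needed to identify the limits. Let $K_n^\mu(x,y)$ be the kernel of the orthogonal projector $S_n^\mu$ onto $\Pi_n$ in $L^2(\mu)$.

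\begin{proposition}\label{prop:first}
If $w>0$ almost everywhere on $K$, then for every bounded Borel function $f$,
$$
N_n^{-1}\int f(x)K_n^\mu(x,x)\,d\mu(x)\to\int f\,d\mu_K .
$$
\end{proposition}

For continuous $f$ and Bernstein--Markov measures this is contained in \cite{BBW}.

The second fact concerns Lebesgue measure only. For a real polynomial $f$, regarded as a multiplication operator on $L^2(K)$, put $f_j:=\sum_mQ_{m+j}fQ_m$. Let $\hat f_\gamma(j)$ be the Fourier coefficients of $f\circ\gamma$. Both vanish for $|j|>\deg f$. Let $g_m=g_{n,m}$ be the multiple of $(1-|m-n|/\sqrt n)_+$ with $\sum_mg_m^2=1$ and $g_m\ge0$, and put $G:=\sum_mg_mQ_m$.

\begin{proposition}\label{prop:words}
For every polynomial $W$ in noncommuting variables indexed by $j$,
$$
\lim_{n\to\infty}r_n^{-1}\tr\big(G\,W((f_j)_j)\,G\big)=\int W\big((\hat f_\gamma(j))_j\big)\,d\lambda(\gamma).
$$
\end{proposition}

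Both proofs use wave packets. Let $R:=\operatorname{diam}K$, let $k$ be an odd integer nearest to $n^{2/3}$, and let $T_k$ be the Chebyshev polynomial. Let $\chi_n$ be the positive multiple of
$$
\big(T_k(|y|/R)/|y|\big)^d\,\mathbf 1_{\{|y|\le R\}}
$$
with norm $1$ in $L^2(\RR^d)$. On $\{|y|\le R\}$ it is a polynomial of degree less than $dk$. Since $|T_k(u)|=|\sin(k\arcsin u)|$, we have $\chi_n(y)^2\le Ck^d(1+k|y|)^{-2d}$. So $\chi_n^2$ is an approximate identity with an integrable, radially decreasing majorant.

For $\sigma=(x,\xi)\in\RR^{2d}$ define $e_\sigma\in L^2(K)$ by
$$
e_\sigma(y):=\chi_n(y-x)e^{in\xi\cdot(y-x)}.
$$
By Plancherel's theorem, every Hilbert--Schmidt operator $T$ defined on $L^2(K)$ satisfies
\begin{equation}\label{resol}
\Big(\frac n{2\pi}\Big)^d\int_{\RR^{2d}}\|Te_\sigma\|^2\,d\sigma=\|T\|_{HS}^2 .
\end{equation}
If $w>0$ almost everywhere, let $\iota:L^2(K)\to L^2(\mu)$ be the isometry that multiplies by $w^{-1/2}$ and vanishes on a Lebesgue null set carrying $\mu_s$.

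\begin{lemma}\label{lem:beam}
Let $w>0$ almost everywhere. For almost every $\sigma\in\Omega$ there are $\delta>0$ and polynomials $p_n$, of degree at most $(1-\delta)n$ for large $n$, such that $\|p_n-\iota e_\sigma\|_{L^2(\mu)}\to0$.
\end{lemma}

\noindent{\bf Proof.}
We may assume that $0<h:=h(\sigma)<1$. With the data of Lemma~\ref{lem:dual}, define vectors $u(y)$, $a$, $b$ by
$$
u_j(y):=\sqrt{\ell_j(y)/h},\qquad a_j:=\sqrt{2\kappa_j/h}\,\sin\frac{t_j}2,\qquad b_j:=-\sqrt{2\kappa_j/h}\,\cos\frac{t_j}2 .
$$
By \eqref{cert}, $\sum\kappa_je^{it_j}=0$, so $a$ and $b$ are orthonormal. Also $|u|=1$ on $K$, $u(x)=a$, and all $a_j>0$. The relation $\xi=\xi(0)$ gives, near $x$,
$$
a\cdot u(y)=1+O(|y-x|^2),\qquad b\cdot u(y)=\frac{\xi\cdot(y-x)}{2h}+O(|y-x|^2).
$$

Fix $\theta\in(h,1)$ and put $q:=\lfloor nh/\theta\rfloor$. Summing over all choices of signs, define
$$
U_n(y):=\frac12\sum_{\eps_j=\pm1}\Big(\sum_j\eps_j(a_j+i\theta b_j)u_j(y)\Big)^{2q}.
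$$
This expression is even in each $u_j$, so it is a polynomial in $y$ of degree at most $q$. It is bounded on $K$ by $2^{2d}$.

The two terms with all signs equal contribute $e^{in\xi\cdot(y-x)}+o(1)$, uniformly for $|y-x|\le n^{-3/5}$. For any other choice of signs, $A(y):=|\sum\eps_ja_ju_j(y)|$ satisfies $A(x)<1$. The squared modulus of the inner sum is at most $A^2+\theta^2(1-A^2)$. So these terms tend to zero uniformly near $x$.

Put $p_n(y):=w(x)^{-1/2}\chi_n(y-x)U_n(y)$ for $y\in K$. This is a polynomial of degree at most $nh/\theta+dk$. The quantity $\|p_n-\iota e_\sigma\|_{L^2(\mu)}^2$ equals
$$
\int_K\chi_n(y-x)^2\Big|U_n(y)\sqrt{\tfrac{w(y)}{w(x)}}-e^{in\xi\cdot(y-x)}\Big|^2dy
+\frac1{w(x)}\int\chi_n(y-x)^2|U_n(y)|^2\,d\mu_s(y).
$$
Since $kn^{-3/5}\to\infty$, both terms tend to zero whenever $x$ is a Lebesgue point of $w$ at which $\mu_s$ has derivative zero. \qed

\medskip

\noindent{\bf Proof of Proposition~\ref{prop:first}.}
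Let $f\ge0$. By \eqref{resol},
$$
\int fK_n^\mu(x,x)\,d\mu=\|\sqrt f\,S_n^\mu\|_{HS}^2\ge\Big(\frac n{2\pi}\Big)^d\int_\Omega\|\sqrt f\,S_n^\mu\iota e_\sigma\|^2\,d\sigma .
$$
By Lemma~\ref{lem:beam}, the last integrand tends to $f(x)$ almost everywhere. Fatou's lemma and \eqref{volume} give
$$
\liminf N_n^{-1}\int fK_n^\mu(x,x)\,d\mu\ge\int f\,d\mu_K .
$$
Equality holds for constants. Applying the same bound to $\sup f-f$ completes the proof. \qed

\medskip

\noindent{\bf Proof of Proposition~\ref{prop:words}.}
Let $X=(X_1,\dots,X_d)$ be the operators of multiplication by the coordinates on $L^2(K)$. Put $\cN:=\sum mQ_m$ and $X(t):=e^{it\cN}Xe^{-it\cN}$. Since $Q_{m'}XQ_m=0$ for $|m-m'|>1$, the function $X(t)$ is a trigonometric polynomial of degree one. Put
$$
u_\sigma:=Ge_\sigma,\qquad \Gamma_\sigma(t):=\frac{\langle X(t)u_\sigma,u_\sigma\rangle}{\|u_\sigma\|^2},\qquad
\EE_nF:=\frac1{r_n}\Big(\frac n{2\pi}\Big)^d\int_{\RR^{2d}}F\,d\sigma .
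$$
Each point $\Gamma_\sigma(t)$ is the barycenter of a probability measure on $K$, so $\Gamma_\sigma\in\cE$. If $u_\sigma=0$, we let $\Gamma_\sigma$ be any fixed ellipse. Define measures $\omega_n$ on $\RR^{2d}\times\cE$ by
$$
\int F\,d\omega_n:=\EE_n\big[F(\sigma,\Gamma_\sigma)\|u_\sigma\|^2\big].
$$
By \eqref{resol}, their total masses $\sum_m g_m^2r_m/r_n$ tend to $1$.

\smallskip

\emph{Step 1: Positions.}
We have $(X_j-x_j)u_\sigma=[X_j,G]e_\sigma+G(X_j-x_j)e_\sigma$, and
$$
\|[X_j,G]\|_{HS}^2\le Cr_n\sum_m(g_{m+1}-g_m)^2=o(r_n).
$$
The functions $(X_j-x_j)e_\sigma$ are the wave packets with window $y_j\chi_n(y)$, whose $L^2$ norm tends to zero. Applying \eqref{resol} to both windows, we get
\begin{equation}\label{position}
\EE_n\|(X_j-x_j)u_\sigma\|^2\to0 .
\end{equation}

\emph{Step 2: Velocities.}
Let $m/n\to1$. By Lemma~\ref{lem:beam}, $\|S_me_\sigma\|^2\to1$ almost everywhere on $\Omega$. By \eqref{resol}, the integral of this function over $\RR^{2d}$ tends to $|\Omega|$. So it converges to $\mathbf 1_\Omega$ in $L^1(\RR^{2d})$. Since $\sum g_mg_{m+1}\to1$, it follows that
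$$
\Psi_n(\sigma):=\sum_mg_mg_{m+1}\|S_me_\sigma\|^2\to\mathbf 1_\Omega\qquad\text{in }L^1(\RR^{2d}).
$$
Differentiating $e_\sigma$, and comparing the blocks of the operators, gives
$$
\nabla_\xi\|S_me_\sigma\|^2=n\langle i[S_m,X]e_\sigma,e_\sigma\rangle,\qquad
\sum_mg_mg_{m+1}\,i[S_m,X]=-G\dot X(0)G .
$$
Hence $\|u_\sigma\|^2\dot\Gamma_\sigma(0)=-n^{-1}\nabla_\xi\Psi_n$.

Let $\Lambda$ be the image of normalized Lebesgue measure on $\Omega$ under $(x,\xi)\mapsto(x,\xi/h(x,\xi))$. For $\phi\in C_c^1(O)$, integration by parts gives
\begin{equation}\label{flux}
\int\phi(\sigma)\,\xi\cdot\dot\gamma(0)\,d\omega_n\to\frac{(d-1)!}{(2\pi)^d}\int_\Omega\operatorname{div}_\xi(\phi\,\xi)\,d\sigma=\int\phi\,d\Lambda .
\end{equation}
The last equality follows from \eqref{volume}, using polar coordinates in $\xi$. By approximation, the two ends of \eqref{flux} agree in the limit for all $\phi\in C_c(O)$.

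\smallskip

\emph{Step 3: The limit of $\omega_n$.}
Let $\omega$ be a vague limit of a subsequence. It has mass at most $1$. By \eqref{position} it is carried by $\{\gamma(0)=x\}$, where $\xi\cdot\dot\gamma(0)\le h(\sigma)$. Apply \eqref{flux} to $\phi/h$ with $\phi\ge0$. As $h=1$ on the support of $\Lambda$ in $O$, we get
$$
\int\phi\,d\Lambda=\int\phi(\sigma)\frac{\xi\cdot\dot\gamma(0)}{h(\sigma)}\,d\omega\le\int\phi(\sigma)\,d\omega .
$$
But $\Lambda(O)=1$. So the $\sigma$-marginal of $\omega$ is $\Lambda$, and $\xi\cdot\dot\gamma(0)=h(\sigma)$ holds $\omega$-almost everywhere. Extremality does not depend on the length of $\xi$, so Theorem~\ref{thm:ellipses} gives $\gamma=\gamma_\sigma$ almost everywhere. No mass is lost in the limit, and we conclude that
\begin{equation}\label{weak}
\EE_n\big[a(\Gamma_\sigma)\|u_\sigma\|^2\big]\to\int a\,d\lambda\qquad\text{for all } a\in C(\cE).
\end{equation}

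\emph{Step 4: Products.}
By the definition of $\Gamma_\sigma$ and \eqref{resol},
$$
\EE_n\|(X_j(t)-\Gamma_{\sigma,j}(t))u_\sigma\|^2
=r_n^{-1}\|X_j(t)G\|_{HS}^2-\EE_n\big[\Gamma_{\sigma,j}(t)^2\|u_\sigma\|^2\big].
$$
The first term on the right does not depend on $t$, because $G$ commutes with $\cN$. The limit of the second does not depend on $t$, by \eqref{weak} and the invariance of $\lambda$. For $t=0$ the left side tends to zero by \eqref{position}, since the mean minimizes the quadratic deviation. Hence it tends to zero for every $t$.

Say that a bounded operator $T$ has symbol $a\in C(\cE)$ if $\EE_n\|(T-a(\Gamma_\sigma))u_\sigma\|^2\to0$. We have shown that $X_j(t)$ has symbol $\gamma_j(t)$. Symbols add and multiply, because $TT'-aa'=T(T'-a')+a'(T-a)$.

Now $f(X(t))=\sum_jf_je^{ijt}$. So $f_j$ is a discrete Fourier coefficient formed from finitely many operators $f(X(t))$, and it has symbol $\hat f_\gamma(j)$. Finally, $r_n^{-1}\tr(GTG)=\EE_n\langle Tu_\sigma,u_\sigma\rangle$, and \eqref{weak} completes the proof. \qed

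\section{Szeg\H{o}'s theorem on convex bodies}\label{proofs}

\noindent{\bf Proof of Theorem~\ref{thm:det}.}
For nondegenerate $\mu$ write $s(\mu):=s(\mu,0)$. By \eqref{detM}, $N_n^{-1}\log(\Delta_n(\mu)/\Delta_n(\fm))$ is the mean of $s_0,\dots,s_n$ with weights $r_0,\dots,r_n$. By Theorem~\ref{thm:limit}, it converges to $s(\mu)$.

Let $\mu$ be arbitrary, and put $\mu_\eta:=\mu+\eta\fm$ for $\eta>0$. Then
$$
\frac d{d\eta}\log\Delta_n(\mu_\eta)=\int_KK_n^{\mu_\eta}(x,x)\,dx=\int\frac{d\fm}{d\mu_\eta}\,K_n^{\mu_\eta}(x,x)\,d\mu_\eta .
$$
The function $d\fm/d\mu_\eta$ is bounded by $1/\eta$ and equals $1/(w+\eta)$ Lebesgue almost everywhere. Proposition~\ref{prop:first} and dominated convergence give, for $0<\eps<T$,
$$
s(\mu_T)-s(\mu_\eps)=\int\log\frac{w+T}{w+\eps}\,d\mu_K .
$$
Both terms on the left are finite, since $s(\mu_\eta)\ge\log\eta$. As $s(\mu_T)=\log T+s(\fm+\mu/T)$, this can be written as
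$$
s(\mu_\eps)=s(\fm+\mu/T)+\int\log\frac{w+\eps}{1+w/T}\,d\mu_K .
$$
Let $T\to\infty$. By \eqref{above}, $s(\fm+\mu/T)\to s(\fm)=0$. Monotone convergence then gives
$$
\int\log(w+\eps)\,d\mu_K=s(\mu_\eps)<\infty .
$$

If $\mu$ is nondegenerate, we let $\eps\downarrow0$ and use \eqref{above} again. If $\mu$ is degenerate, then $w=0$ almost everywhere. In that case $\limsup(\det M_n(\mu))^{1/r_n}\le e^{s(\mu_\eps)}=\eps$ for every $\eps>0$. \qed

\smallskip

Together with \eqref{product}, this gives an analogue of Verblunsky's formula. For nondegenerate $\mu$,
$$
\exp\int\log w\,d\mu_K=\frac{d!}{\Gamma(1+d/2)^2}\,\frac{\mu(K)}{|K|}\prod_{m\ge0}(1-\alpha_m^2).
$$
Thus $\log w\in L^1(\mu_K)$ if and only if $\sum\alpha_m^2<\infty$.

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:eig}.}
By Theorem~\ref{thm:ellipses},
\begin{equation}\label{fubini}
\int\frac1{2\pi}\int_0^{2\pi}f(\gamma(t))\,dt\,d\lambda(\gamma)=\int f\,d\mu_K\qquad\text{for Borel } f\ge0 .
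\end{equation}
Since $\mu_K$ is absolutely continuous and $\log^+w\in L^1(\mu_K)$, the function $\cG_w$ is well defined almost everywhere, and $\log^+\cG_w\in L^1(\lambda)$. We shall prove that
\begin{equation}\label{goal}
s(\mu,\tau)=\int\log\big(\cG_w(\gamma)+\tau\big)\,d\lambda(\gamma)\qquad\text{for all }\tau>0 .
\end{equation}
This suffices. Indeed, the functions $\log\frac{x+\tau}{x+1}$ and the constants span a dense subspace of $C[0,\infty]$, by the uniqueness theorem for Stieltjes transforms. So \eqref{goal} implies weak convergence of the eigenvalue distributions on $[0,\infty]$, and the limit has no mass at $\infty$.

\smallskip

\emph{Case} 1: $\mu=w\,dx$, where $w$ is a polynomial that is positive on $K$.
By homogeneity we may assume that $w=1-f$ with $\max_K|f|<1$. The operator $M_m(\mu)$ is a Schur complement, and a Neumann series gives
\begin{equation}\label{neumann}
M_m(\mu)=Q_m-\sum_{k\ge0}Q_mf(S_{m-1}f)^kQ_m=\Big(I-\sum_{k\ge0}W_k((f_j)_j)\Big)Q_m .
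\end{equation}
Here $W_k((f_j)_j)$ is the finite sum of the products $f_{j_k}\cdots f_{j_0}$ over all indices with
$$
j_0+\dots+j_i<0\quad(0\le i<k),\qquad j_0+\dots+j_k=0 .
$$
The polynomials $W_k$ do not depend on $m$, and the $k$th term of \eqref{neumann} has norm at most $\max_K|f|^{k+1}$.

Now make the same computation in $L^2$ of the circle with the weight $w\circ\gamma$. Replace $Q_m$ and $S_{m-1}$ by the projectors onto the constants and onto the negative frequencies. This gives
$$
1-\sum_{k\ge0}W_k\big((\hat f_\gamma(j))_j\big)
=\inf_q\frac1{2\pi}\int_0^{2\pi}|1-q(t)|^2w(\gamma(t))\,dt=\cG_w(\gamma),
$$
with the same bound on the terms. The infimum is over trigonometric polynomials $q$ with negative frequencies, and the last equality is the classical theorem of Szeg\H{o}.

Truncating both series and applying Proposition~\ref{prop:words}, we obtain
$$
r_n^{-1}\sum_mg_m^2\tr\phi(M_m(\mu))\to\int\phi(\cG_w)\,d\lambda
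$$
for every polynomial $\phi$. By uniform approximation on $[0,2]$, this holds also for $\phi(x)=\log(x+\tau)$. For this $\phi$ the left side converges to $s(\mu,\tau)$ by Theorem~\ref{thm:limit}. This proves \eqref{goal}.

\smallskip

\emph{Case} 2: $\log w\in L^1(\mu_K)$.
Suppose that $\mu_1\le\mu_2$ are nondegenerate and that $s(\mu_1)$ is finite. The ordered eigenvalues of $M_n(\mu_1)$ do not exceed those of $M_n(\mu_2)$. Since $\frac{y+\tau}{x+\tau}\le\frac yx$ for $0<x\le y$, we get
$$
0\le s(\mu_2,\tau)-s(\mu_1,\tau)\le s(\mu_2)-s(\mu_1).
$$
Let $\tilde w$ be a polynomial that is positive on $K$. Take $\mu_2=\max(w,\tilde w)\,dx+\mu_s$, and let $\mu_1$ be first $\mu$ and then $\tilde w\,dx$. Theorem~\ref{thm:det} gives
$$
|s(\mu,\tau)-s(\tilde w\,dx,\tau)|\le\int|\log w-\log\tilde w|\,d\mu_K .
$$
By \eqref{fubini}, the right sides of \eqref{goal} for $w$ and $\tilde w$ differ by at most the same integral. This integral can be made arbitrarily small, so \eqref{goal} follows from Case~1.

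\smallskip

\emph{Case} 3: $\mu$ is arbitrary.
Case~2 applies to $\mu+\eps\fm$. As $\eps\downarrow0$, the left side of \eqref{goal} converges to $s(\mu,\tau)$ by \eqref{above}. The right side converges by monotone convergence, because $\cG_{w+\eps}\downarrow\cG_w$ almost everywhere. \qed

\section{Szeg\H{o}'s theorem on the sphere}\label{sphere}

Now let $\fm$ be the normalized surface measure on $\SS^d\subset\RR^{d+1}$, $d\ge2$. Let $\cV_n$ be the space of spherical harmonics of degree $n$, of dimension $r_n$, and define $M_n(\mu)$ by \eqref{defM}. Let $\lambda$ be the rotation invariant probability measure on the great circles, parametrized by arc length.

\begin{theorem}\label{thm:sphere}
For every measure $\mu=w\,d\fm+\mu_s$ on $\SS^d$,
$$
\lim_{n\to\infty}(\det M_n(\mu))^{1/r_n}=\exp\int\log w\,d\fm .
$$
Moreover, $r_n^{-1}\tr\phi(M_n(\mu))\to\int\phi(\cG_w)\,d\lambda$ for every bounded continuous $\phi$.
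\end{theorem}

\noindent{\bf Proof.}
Section~\ref{proofs} uses only Theorem~\ref{thm:limit}, Propositions~\ref{prop:first} and~\ref{prop:words}, and \eqref{fubini}. The value of the constant in \eqref{product} plays no role. On the sphere, with $\mu_K$ replaced by $\fm$, identity \eqref{fubini} holds by symmetry. We verify the other three statements.

\smallskip

\emph{Theorem~\ref{thm:limit}.}
Put $A_j:=Q_{m+1}x_jQ_m$ and $c_m:=\sum_j\|A_j\|_{HS}^2$. By Schur's lemma,
$$
\sum_jA_j^*A_j=\frac{c_m}{r_m}I\ \text{ on }\cV_m,\qquad \sum_jA_jA_j^*=\frac{c_m}{r_{m+1}}I\ \text{ on }\cV_{m+1}.
$$
Hence $\Phi_m(Y):=(r_{m+1}/c_m)\sum_jA_jYA_j^*$ preserves positivity and satisfies \eqref{unital}. By parity $Q_mx_jQ_m=0$. So $|x|^2=1$ gives $c_m+c_{m-1}=r_m$, that is, $c_m=\binom{m+d-1}{d-1}$.

Define $F$ as in Proposition~\ref{prop:rellich}, now with $Y_m$ acting on $\cV_m$ and with $q_{m,i}-Y_mp_{m,i}\in\Pi_{m-1}$. Expanding the inequality $\iint(1-x\cdot y)F^2\,d\fm(x)\,d\mu(y)\ge0$, we get
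$$
\sum_m\tr(Y_m^*M_mY_m)\ge2\sum_m\frac{c_m}{r_{m+1}}\tr\big(Y_{m+1}^*M_{m+1}\Phi_m(Y_m)\big).
$$
As before, this extends to degenerate measures and to $M_m+\tau$. Take $Y_m=g_m(M_m+\tau)^{-1/2}$. Lemma~\ref{lem:det} gives \eqref{chain} with $\rho_m=(m+d)/(m+1)$, and the rest of the proof is unchanged.

\smallskip

\emph{Proposition~\ref{prop:first}.}
Let $\ha$ be smooth, supported in $[0,1]$, equal to $1$ on $[0,1-\delta]$, and with values in $[0,1]$. By \cite{NPW},
$$
|L_n(x,y)|\le Cn^d\big(1+n\arccos(x\cdot y)\big)^{-d}.
$$
At almost every $x$, Lebesgue differentiation therefore gives
$$
K_n^\mu(x,x)\ge\frac{L_n(x,x)^2}{\int L_n(x,y)^2\,d\mu(y)}
=\frac{\big(\sum_m\ha(m/n)r_m\big)^2}{(w(x)+o(1))\sum_m\ha(m/n)^2r_m}.
$$
Letting $\delta\to0$, we find $\liminf N_n^{-1}K_n^\mu(x,x)w(x)\ge1$ almost everywhere. Fatou's lemma, applied to $f\ge0$ and to $\sup f-f$, proves the statement.

\smallskip

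\emph{Proposition~\ref{prop:words}.}
Here the statement is classical. The operator
$$
\cN=\big(-\Delta+(d-1)^2/4\big)^{1/2}-(d-1)/2
$$
is pseudodifferential, with principal symbol $|\xi|$. By Egorov's theorem, $f_j$ is a pseudodifferential operator of order zero with principal symbol $\hat f_\gamma(j)$. For any operator $T$ of order zero, $r_n^{-1}\tr(Q_nT)$ converges to the mean of its principal symbol over the unit cosphere bundle \cite{We,Wi}. \qed

\section{The theorem fails without convexity}\label{fails}

In the proof of Theorem~\ref{thm:limit}, convexity enters only through the sign in \eqref{div}. It cannot be omitted, even for a linear weight.

Let $K=[-2,-1]\cup[1,2]$ and $d\mu=(3-x)\,dx$. Let $p_n$ be the monic orthogonal polynomials for Lebesgue measure on $K$. By symmetry they satisfy $p_{n+1}=xp_n-a_n^2p_{n-1}$. Christoffel's formula gives $M_n(\mu)=p_{n+1}(3)/p_n(3)$, and therefore
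$$
a_n^2=M_{n-1}(\mu)\big(3-M_n(\mu)\big).
$$
If $M_n(\mu)$ converged, then so would $a_n$. By Blumenthal's theorem \cite{Ch}, the set of limit points of $K$ would then be an interval, which it is not. So the limit in Theorem~\ref{thm:det} does not exist for this set.

\end{document}
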